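# Quasi-periodic and almost periodic solutions of the forced Kirchhoff equation on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Montalto proved that the quasi-periodically forced Kirchhoff equation on the circle has small, linearly stable, quasi-periodic solutions for most frequencies. Corsi and Montalto extended the existence result to $\mathbb T^d$. We prove existence, reducibility and linear stability on every bounded open subset of $\mathbb R^d$ and on every compact Riemannian manifold. The only spectral hypothesis is a polynomial bound on the eigenvalue counting function, and we show that no weaker bound suffices. We also treat forcing with infinitely many frequencies, and frequencies confined to any prescribed Diophantine ray.

## 1. Introduction and results

Let $\Lambda$ be a self-adjoint operator on a real Hilbert space $H$, with an orthonormal basis of eigenvectors and eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$. We assume only that, for some $d$,
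$$\#\{j:\lambda_j\le x\}\le C(1+x)^d. \tag{W}$$
Let $H^s$ be the space with norm $\|\Lambda^s\cdot\|$. Let $m$ be real analytic near $0$, with $m(0)=1$. For $\delta>0$ we study
$$u_{tt}+m(\|\Lambda u\|^2)\,\Lambda^2u=\delta f(\omega t),\qquad f:\mathbb T^\nu\to H. \tag{1}$$

Kirchhoff's equation is the case $\Lambda^2=-\Delta$, $m(z)=1+z$. Hypothesis (W) holds for the Dirichlet Laplacian on **any** bounded open subset of $\mathbb R^d$, by comparison with a cube. It holds on **any** compact Riemannian manifold, by Weyl's law. Zero modes are discussed after Theorem 4.

A *response solution* is a continuous $u:\mathbb T^\nu\to H^1$ that solves, in the sense of distributions,
$$(\omega\cdot\partial_\varphi)^2u+m(\|\Lambda u\|^2)\Lambda^2u=\delta f.$$
Then $u(\omega t)$ solves (1).

Put $\mathcal E^s=H^{s+1/2}\times H^{s-1/2}$, so that $\mathcal E^{1/2}$ is the energy space. Let $U(t)$ be the propagator of (1) linearized at $u(\omega t)$. We call $u$ *linearly stable in $\mathcal E^s$* if $U(t)$ is bounded on $\mathcal E^s$ uniformly in $t\in\mathbb R$. We call $u$ *reducible* if
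$$U(t)=\Phi(\omega t)e^{tY}\Phi(0)^{-1},$$
where $Y$ is skew-adjoint on $\mathcal E^0$ and $\Phi(\varphi)^{\pm1}$ are bounded, symplectic and strongly continuous in $\varphi$.

### Previous results

* Baldi [1] proved existence for **periodic** forcing ($\nu=1$) on smooth bounded domains and on $\mathbb T^d$. His method does not give stability.
* Montalto [9] proved existence and linear stability for $\nu<\infty$ on the **circle**, for a set of $\omega$ of asymptotically full measure.
* Corsi and Montalto [6] proved existence on the **standard torus** $\mathbb T^d$ for most $\omega$ on a ray. The direction of the ray must satisfy both a linear and a quadratic Diophantine condition. For stability they refer to [10], where the linearization at a given small quasi-periodic function on $\mathbb T^d$ is shown to be reducible for most $\omega$ in a domain of $\mathbb R^\nu$. The solutions in [6, 9] have finite regularity.
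* Tori with internal frequencies, which is a different problem, were constructed for unforced equations on $\mathbb T^d$ [4] and for one-dimensional forced equations with an additional Fourier multiplier as a parameter [5].
* Almost periodic response solutions are known for a quasi-linear Airy equation on the circle [7].

To my knowledge, no result was available for $\nu\ge2$ on a general domain or manifold, nor for $\nu=\infty$ even on the circle.

### New results

Let $I$ be a compact interval of positive length, and let $\mathbb P$ be the normalized product Lebesgue measure on $I^\nu$. Fix an integer $s\ge2$.

**Theorem 1 (arbitrary domains).** Assume (W) and $\nu<\infty$. There are $q=q(\nu,d,s)$ and $c,C>0$ with the following property. Suppose that
$$\|f\|_{C^q(\mathbb T^\nu;H^q)}\le1,\qquad 0<\gamma\le1,\qquad \delta^2\le c\gamma^3.$$
Then there is a compact set $\mathcal G\subset I^\nu$ with $\mathbb P(I^\nu\setminus\mathcal G)\le C\gamma$ such that, for every $\omega\in\mathcal G$:

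(a) There is a response solution with $\|u\|_{C^s(\mathbb T^\nu;H^s)}\le C\delta/\gamma$.

(b) It is reducible, and it is linearly stable in $\mathcal E^{s'}$ for $0\le s'\le s$.

(c) If $f\in C^l(\mathbb T^\nu;H^l)$ for every $l$, then the same holds for $u$, and $u$ is linearly stable in $\mathcal E^{s'}$ for all $s'\ge0$. No further restriction on $\delta$ or $\omega$ is needed.

In particular, the exceptional set can be taken of measure $O(\delta^{2/3})$.

For $\nu=\infty$, Fourier indices $\ell$ are finitely supported integer sequences. We put $|\ell|=\sum_i i^b|\ell_i|$, where $b=0$ if $\nu<\infty$, and $b>0$ is arbitrary but fixed if $\nu=\infty$. We write $\hat g_j(\ell)$ for the Fourier coefficients of the $j$-th component of $g$.

**Theorem 2 (infinitely many frequencies).** Assume (W) and $\nu=\infty$. Then Theorem 1(a),(b) holds for a suitable $q$, with the norms of $C^l(\mathbb T^\nu;H^l)$, $l=q,s$, replaced by
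$$\sum_{\ell,j}\exp\!\big(l\,(|\ell|+\lambda_j)^{1/(1+b)}\big)\,|\hat g_j(\ell)|.$$

**Theorem 3 (every Diophantine ray).** Assume (W) and $\nu<\infty$. Let $|\bar\omega\cdot\ell|\ge\gamma_0|\ell|^{-\tau_0}$ for all $\ell\ne0$, where $\gamma_0>0$. Let $\Xi\subset(0,\infty)$ be a compact interval. There is $q=q(\nu,d,\tau_0,s)$ such that, for every $f\in C^q(\mathbb T^\nu;H^q)$ and every $\varepsilon>0$, there are $\delta_0,C>0$ with the following property.

For each $\delta\le\delta_0$ and all $\xi\in\Xi$ outside a set of measure at most $\varepsilon$, equation (1) with $\omega=\xi\bar\omega$ has a response solution. It satisfies $\|u\|_{C^s(\mathbb T^\nu;H^s)}\le C\delta$ and is linearly stable in $\mathcal E^0$.

**Theorem 4 (optimality of (W)).** Let $\mathcal N:[0,\infty)\to[1,\infty)$ be nondecreasing and not bounded by any polynomial. There are an operator $\Lambda$ with $\#\{j:\lambda_j\le x\}\le\mathcal N(x)$ and a forcing $f\in\bigcap_lC^l(\mathbb T^\nu;H^l)$ such that (1), with $m(z)=1+z$, has no response solution for any $\delta>0$ and any $\omega$ with $\omega_1\neq0$.

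**Zero modes.** On a closed manifold, or with Neumann conditions, $\Lambda$ has a finite-dimensional kernel. The kernel component solves the decoupled equation $\ddot u_0=\delta f_0$. If $f_0$ has zero mean, which is necessary, then
$$u_0=\delta(\omega\cdot\partial_\varphi)^{-2}f_0=O(\delta\gamma^{-2})$$
by the Diophantine condition (4) below. As in [9], stability then refers to initial velocities orthogonal to the kernel.

Thus Theorem 1 on the circle, with $\gamma=\delta^{1/3}$, recovers the stable solutions of [9]. Theorem 3 on $\mathbb T^d$ recovers the main theorem of [6] without its quadratic Diophantine condition.

As in [1], the assumption $f(\varphi)\in H^q$ includes compatibility conditions at the boundary. We do not optimize $q$, and we do not claim reducibility in Theorem 3.

### Method

The spectral subspaces of $\Lambda$ are invariant under the nonlinearity, a fact already used in [1]. We run a single finite-dimensional iteration of growing dimension. Each step improves both the solution and a Floquet reduction of its linearization. A new mode enters already almost reduced, by means of the classical amplitude–phase (Ermakov) equation. The normal form is a full matrix, so no separation of eigenvalues is needed. No tame estimate for a complete reduction is needed either, which avoids the obstruction described in [6].

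Several ingredients are borrowed:

* Approximation on shrinking analytic strips is due to Moser [11].
* Melnikov conditions that lose space derivatives appear in [2, 10].
* In Section 5, resonances are removed by rotations as in Moser–Pöschel [12] and Eliasson [8], and parameters are excluded by a Krein-type monotonicity argument (compare [3]).

## 2. Setting

After rescaling $t$, $\Lambda$ and $u$, we may assume that $|\omega_i|\le1$ for all frequencies considered.

### Weights

Let $A$ be a large constant. Define $W=e^w$ and $\theta$ by
$$W(x)=A(8+x)^p,\qquad\theta=\tfrac12\qquad(\nu<\infty),$$
$$W(x)=Ae^{C_b(1+x^\theta)},\qquad\theta=\tfrac1{1+b}\qquad(\nu=\infty).$$
Here $p=\max(\nu,d)$, except that $p=\max(\nu,d,\tau_0)$ for Theorem 3. The function $w$ is increasing and $w(x)/x^\theta$ is nonincreasing. In particular $w$ is subadditive. For $A$ and $C_b$ large,
$$\#\{\ell:|\ell|\le x\}\le W(x),\qquad\#\{j:\lambda_j\le x\}\le W(x),\qquad A(1+x)\le W(x). \tag{2}$$
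Indeed, for $\nu=\infty$ the first count is at most
$$e^{tx}\prod_i\coth(ti^b/2)\le\exp(tx+Ct^{-1/b}),$$
and we take $t=x^{-b/(1+b)}$. Ordering the $\ell$ by length, (2) gives $\sum_\ell W(|\ell|)^{-2}\le2$.

Put
$$\|g\|_l=\sum_{\ell,j}W(\max(|\ell|,\lambda_j))^l\,|\hat g_j(\ell)|.$$
These norms and those in the theorems control each other, after a change of index that is independent of $A$. So it suffices to assume $\|f\|_q\le1$ and to estimate $\|u\|_s$, for arbitrary $s$ and suitable $q$. Set
$$\eta=\delta/\gamma,\qquad\epsilon=\eta^2/\gamma\le c.$$

### First-order form

The variable $y=(y^1,y^2)=(\Lambda^{1/2}u,\Lambda^{-1/2}u_t)$ identifies $\mathcal E^s$ with $\mathbf H^s=H^s\times H^s$. With $D=\omega\cdot\partial_\varphi$, we must solve
$$Dy=V(y)+F,$$
where
$$V(y)=\big(\Lambda y^2,\,-m(\langle\Lambda y^1,y^1\rangle)\Lambda y^1\big),\qquad F=(0,\delta\Lambda^{-1/2}f).$$
The linearization is $X(y)=V'(y)=J\mathcal H$, with
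$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\mathcal H=\operatorname{diag}\big(m\Lambda+2m'\,\Lambda y^1\otimes\Lambda y^1,\ \Lambda\big), \tag{3}$$
where $m$ and $m'$ are evaluated at $\langle\Lambda y^1,y^1\rangle$.

A matrix is *Hamiltonian* if it is $J$ times a real symmetric matrix. A *normal form* is a real symmetric matrix $S$ commuting with $J$. For such $S$, the matrix $e^{tJS}$ is orthogonal.

A real symplectic change of variables $\Phi(\varphi)$ transforms a Hamiltonian $X$ into the Hamiltonian matrix
$$\Phi^\#X=\Phi^{-1}(X\Phi-D\Phi).$$
Since $\Phi^{-1}=-J\Phi^TJ$, the matrices $\Phi$ and $\Phi^{-1}$ have the same norms below.

### Norms

All objects depend on $\omega$ in some parameter set, continuously for the product topology. Lipschitz constants refer to the distance $\sup_i|\omega_i-\omega_i'|$.

Put $\langle0\rangle=1$, and $\langle\ell\rangle=W(|\ell|)$ for $\ell\ne0$. For scalar, vector or matrix functions, with Euclidean and operator norms, define
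$$|g|_{r,t}=\sum_\ell\langle\ell\rangle^te^{r|\ell|}\Big(\sup_\omega\|\hat g(\ell)\|+\gamma\operatorname{Lip}_\omega\hat g(\ell)\Big),\qquad|g|_r=|g|_{r,0}.$$
These are Banach algebra norms, with $|1|_{r,t}=1$. We write $\operatorname{av}g=\hat g(0)$, and $\Pi_K$ for the truncation to $|\ell|\le K$. Every parameter set will satisfy
$$|\omega\cdot\ell|\ge\gamma\langle\ell\rangle^{-2}\quad(\ell\ne0),\qquad\text{and hence}\qquad|(\omega\cdot\ell)^{-1}|_0\le\gamma^{-1}\langle\ell\rangle^5. \tag{4}$$

### Scales

Put $\chi=2^\theta<2$. We use space cutoffs $N_n$, Fourier cutoffs $K_n$, and $M_n=W(K_n)$. They will satisfy, for a fixed $k\ge1$,
$$\begin{gathered}N_0=\lambda_1/2,\qquad2N_n\le N_{n+1}\le2K_n,\qquad K_{n+1}\ge2K_n,\\ M_{n+1}\le M_n^\chi,\qquad M_n\le W(N_n)^k.\end{gathered} \tag{5}$$
Let $\mathbf H_n\subset\mathbf H^0$ be spanned by the modes with $\lambda_j\le N_n$. For $A$ large,
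$$2^n\le M_n,\qquad1+N_{n+1}\le M_n,\qquad\dim\mathbf H_{n+1}\le2M_n^2.$$
Given a large $\beta$, put
$$\beta'=(k+1)\beta,\qquad B=\frac{4\beta'}{2-\chi},\qquad q=k(1+2B+\beta'),$$
$$\sigma_n=\beta'\,\frac{w(K_n)}{K_n},\qquad r_n=B\,\frac{w(K_n)}{K_n}.$$
Then $r_{n+1}\le\frac\chi2r_n=r_n-2\sigma_n$.

Within step $n$ we drop the index from $M,K,r,\sigma$. The inequality $w(x)\le w(K)(1+x/K)$ gives $W(x)^te^{-\sigma x}\le M^t$ for $0\le t\le\beta'$. Hence, for such $t$ and for $r'\ge\sigma$,
$$|g|_{r'-\sigma,t}\le M^t|g|_{r'},\qquad|(1-\Pi_K)g|_{r'-\sigma}\le M^{-\beta'}|g|_{r'},\qquad\sum_\ell e^{-\sigma|\ell|}\le2M^2. \tag{6}$$
Let $F_n$ be the part of $F$ with $\max(|\ell|,\lambda_j)\le N_n$. Then $F_0=0$, and
$$|F_{n+1}-F_n|_r\le\delta\lambda_1^{-1/2}e^{2rK}W(N_n)^{-q}\le\delta M^{-\beta'}. \tag{7}$$

### Order of the constants

An absolute exponent $\tau$ and the number $k$ are specified in Sections 4 and 5. The notation $x\lesssim x'$ means $x\le M^\kappa x'$, where **$\kappa$ depends only on $\tau$**.

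We first choose $\beta$ large in terms of $\tau,\theta,s$. We then choose $A$ large, and finally $c$ small. Unless stated otherwise, constants $C$ in the proofs do not depend on $A$ or $n$. They can therefore be absorbed into a factor $M\ge A$.

## 3. The iteration

At stage $n$ we have, on a parameter set, a real function $y_n:\mathbb T^\nu\to\mathbf H_n$, a symplectic $\Phi_n(\varphi)$ on $\mathbf H_n$, and a normal form $S_n$ on $\mathbf H_n$. Define
$$E_n=Dy_n-V(y_n)-F_n,\qquad R_n=\Phi_n^\#X(y_n)-JS_n,\qquad a_n=m(\langle\Lambda y_n^1,y_n^1\rangle).$$
The inductive hypothesis is
$$\begin{gathered}|y_n|_{r_n,k\beta}+|\Lambda y_n|_{r_n,k\beta}\le(1-2^{-n})\eta,\\ |E_n|_{r_n}\le\delta M_n^{-\beta'},\qquad|R_n|_{r_n}\le\eta^2M_n^{-\beta}.\end{gathered}\tag{8}$$
It holds for $n=0$, because $\mathbf H_0=\{0\}$.

### Adding modes

**Lemma 1.** Assume (8). For each $j$ with $N_n<\lambda_j\le N_{n+1}$ there are a symplectic $2\times2$ matrix $T_j(\varphi)$ and a real $\hat\lambda_j$, both depending on $\omega$, with
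$$\|T_j(\varphi)\|\le2,\qquad|\hat\lambda_j-\lambda_j\operatorname{av}\sqrt{a_n}\,|_0\le C\eta^2. \tag{9}$$
On $\mathbf H_{n+1}$, the matrices $\Phi'=\Phi_n\oplus\bigoplus_jT_j$ and $S'=S_n\oplus\bigoplus_j\hat\lambda_j\mathrm{Id}_2$ satisfy
$$\Phi'^\#X(y_n)=JS'+R',\qquad|\Phi'|_{r-\sigma}\le|\Phi_n|_r+M^7,\qquad|R'|_{r-\sigma}\le\eta^2M^{13-\beta}.$$

*Proof.* Write $a=a_n$ and $\lambda=\lambda_j$. Since $y_n$ takes values in $\mathbf H_n$, the matrix $X(y_n)$ is the direct sum of its restriction to $\mathbf H_n$ and the blocks
$$X_j=\lambda\begin{pmatrix}0&1\\-a&0\end{pmatrix}.$$
By (8), $|a-1|_{r,k\beta}\le C\eta^2$.

*Amplitude.* Consider the equation
$$z=(4+\lambda^{-2}D^2)^{-1}\Pi_{N_n}G(z),\qquad G(z)=(1+z)^{-3}-1+3z-(a-1)(1+z). \tag{10}$$
For $|\ell|\le N_n$, the function $\omega\cdot\ell/\lambda$ has modulus and Lipschitz constant at most $1$. So the Fourier multiplier in (10) has norm at most $\frac13+\frac29<1$.

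The right side of (10) is therefore a contraction on a ball $|z|_{r,k\beta}\le C\eta^2$ of real functions. Let $z$ be its fixed point, and put $\rho=1+z$. Then
$$\psi_j:=\lambda^{-2}D^2\rho+a\rho-\rho^{-3}=-(1-\Pi_{N_n})G(z),$$
and by (5),
$$|\psi_j|_r\le C\eta^2W(N_n)^{-k\beta}\le C\eta^2M^{-\beta}.$$
Direct multiplication gives
$$T^\#X_j=\lambda\rho^{-2}J-\lambda\rho\psi_j\begin{pmatrix}0&0\\1&0\end{pmatrix}\qquad\text{for}\qquad T=\begin{pmatrix}\rho&0\\\lambda^{-1}D\rho&\rho^{-1}\end{pmatrix}.$$
Since $z=\Pi_{N_n}z$, we have $|T-1|_r\le C\eta^2$.

*Phase.* Put
$$\hat\lambda_j=\lambda\operatorname{av}\rho^{-2},\qquad\alpha=D^{-1}(\lambda\rho^{-2}-\hat\lambda_j),\qquad T_j=Te^{\alpha J}.$$
Then $\|T_j(\varphi)\|\le2$, and
$$T_j^\#X_j=\hat\lambda_jJ-\lambda\rho\psi_j\,e^{-\alpha J}\begin{pmatrix}0&0\\1&0\end{pmatrix}e^{\alpha J}.$$
By (4), $|\alpha|_{r,1}\le C\lambda\epsilon$. The function $\alpha$ may be large, but it is real on $\mathbb T^\nu$. So, for real $v$ with $|v_i|\le ri^b$ and for $c$ small,
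$$|\operatorname{Im}\alpha(\varphi+\mathrm iv)|\le\sum_\ell|\hat\alpha(\ell)|(e^{r|\ell|}-1)\le r|\alpha|_{r,1}\le CB\epsilon\log M\le\log M.$$
Consequently the supremum of $e^{\pm\mathrm i\alpha(\varphi+\mathrm iv)}$, plus $\gamma$ times its Lipschitz constant in $\omega$, is at most $M(1+|\alpha|_r)\le M^2$.

Taking $v_i=-ri^b\operatorname{sign}\ell_i$ bounds the $\ell$-th Fourier coefficient of $e^{\pm\mathrm i\alpha}$, in the norm $|\cdot|_0$, by $M^2e^{-r|\ell|}$. By (6), $|e^{\pm\alpha J}|_{r-\sigma}\le4M^4$.

There are at most $M^2$ new modes. Summing over them gives the bound on $\Phi'$, and also
$$|R'|_{r-\sigma}\le|R_n|_r+M^{12}\max_j|\psi_j|_r\le\eta^2M^{13-\beta}. \tag{11}$$

Finally, $\rho^{-4}-a=(\lambda^{-2}D^2z-\psi_j)/\rho$. Since $|D^2z|_0\le4|z|_{0,2}$ and $\lambda\le M$, this gives $|\rho^{-2}-\sqrt a|_0\le C\eta^2\lambda^{-2}$. This proves (9). ∎

### The correction step

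Let $\mu_1\le\dots\le\mu_L$ be the eigenvalues of $S'$ on $\ker(J-\mathrm i)$, in the complexification of $\mathbf H_{n+1}$. Here $L=\frac12\dim\mathbf H_{n+1}$.

Suppose that each index $j\le L$ carries a Fourier index $\ell^j$, called its *label*. We require that the labels do not depend on $\omega$, and that eigenvalues with different labels never coincide. Let $P_\ell$ be the spectral projection of $S'$ on $\mathbf H_{n+1}$ for the eigenvalues labelled $\ell$. Put
$$\Gamma(\varphi)=\sum_\ell e^{(\ell\cdot\varphi)J}P_\ell.$$
This matrix is orthogonal and symplectic, and it commutes with $S'$. For Theorems 1 and 2 all labels will be $0$, so that $\Gamma=1$.

We make two assumptions.

**(A1)** The quantities $|\Phi'|_{r-\sigma}$, $\sup\|S'\|$, $\operatorname{Lip}S'$ and $|\Gamma|_{r_{n+1}}$ are at most $M^\tau$. Moreover, $\Gamma=1$ or $\gamma=1$.

**(A2)** For $|\ell|\le K$ and all $j,j'$, the numbers
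$$\omega\cdot\ell-\mu_j,\qquad\omega\cdot\ell-\mu_j-\mu_{j'},\qquad\omega\cdot\ell-\mu_j+\mu_{j'}$$
have modulus at least $\gamma M^{-\tau}$. The third condition is omitted when $\ell=\ell^j-\ell^{j'}$.

**Lemma 2.** Assume (8), (A1) and (A2). Then (8) holds at stage $n+1$, with
$$y_{n+1}=y_n+h_n,\qquad\Phi_{n+1}=\Phi'e^{\Psi_n}\Gamma,\qquad S_{n+1}=S'+Z_n-\sum_\ell(\omega\cdot\ell)P_\ell.$$
Here $\Psi_n$ is Hamiltonian, $Z_n$ is a normal form, and
$$|h_n|_{r-\sigma}\le\eta M^{-\beta},\qquad|\Psi_n|_{r-\sigma}\le\epsilon M^{-\beta/2},\qquad|Z_n|_0\le\eta^2M^{-\beta/2}. \tag{12}$$

*Proof.* We will use twice the inequality
$$\operatorname{Lip}(\mathcal A^{-1})\le\sup\|\mathcal A^{-1}\|^2\operatorname{Lip}\mathcal A. \tag{13}$$

*Step 1: the solution.* Put $E'=E_n-(F_{n+1}-F_n)$. By (7), $|E'|_r\le2\delta M^{-\beta'}$. Define
$$Q(h)=V(y_n+h)-V(y_n)-X(y_n)h,\qquad\mathcal F(\zeta)=R'\zeta+\Phi'^{-1}\big(Q(\Phi'\zeta)-E'\big).$$
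If $h_n=\Phi'\zeta$, then
$$E_{n+1}=\Phi'\big((D-JS')\zeta-\mathcal F(\zeta)\big).$$

The matrix $\mathrm i\omega\cdot\ell-JS'$ is skew-Hermitian, with eigenvalues $\mathrm i(\omega\cdot\ell\mp\mu_j)$. By (A1), (A2) and (13), the multiplier $\mathcal K=(D-JS')^{-1}\Pi_K$ has norm $\lesssim\gamma^{-1}$.

On the ball $|\zeta|_{r-\sigma}\le\eta M^{-\beta}$, the function $h=\Phi'\zeta$ satisfies $|h|_{r-\sigma}+|\Lambda h|_{r-\sigma}\le\eta$. So (3) gives
$$|X(y_n+h)-X(y_n)|_{r-\sigma}\le CM\eta\,|h|_{r-\sigma}\qquad\text{on }\mathbf H_{n+1}. \tag{14}$$
Thus, on this ball, $\mathcal F$ has Lipschitz constant $\lesssim\eta^2M^{-\beta}$ in $\zeta$, and $\mathcal{KF}$ has Lipschitz constant $\lesssim M^{-\beta}$. Also
$$|\mathcal{KF}(0)|_{r-\sigma}\lesssim\gamma^{-1}|E'|_r\lesssim\eta M^{-\beta'},\qquad\beta'\ge2\beta.$$
Hence $\mathcal{KF}$ has a real fixed point $\zeta$ in the ball. It satisfies
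$$|\mathcal F(\zeta)|_{r-\sigma}\lesssim|E'|_r,\qquad E_{n+1}=-\Phi'(1-\Pi_K)\mathcal F(\zeta).$$
Using (6), we obtain
$$|h_n|_{r-\sigma}\lesssim\gamma^{-1}|E'|_r,\qquad|E_{n+1}|_{r_{n+1}}\lesssim M^{-\beta'}|E'|_r. \tag{15}$$

Since $\chi<2$ and $\beta$ is large, $|E_{n+1}|_{r_{n+1}}\le\delta M^{-\chi\beta'}\le\delta M_{n+1}^{-\beta'}$. By (6) again,
$$|h_n|_{r_{n+1},k\beta}+|\Lambda h_n|_{r_{n+1},k\beta}\lesssim\eta M^{k\beta-\beta'}=\eta M^{-\beta},$$
so the left side is at most $2^{-n-1}\eta$. This proves the first two parts of (8) at stage $n+1$.

*Step 2: the linearization.* Write $\Phi'^\#X(y_{n+1})=JS'+R''$. By (14),
$$|R''-R'|_{r-\sigma}\lesssim\eta|h_n|_{r-\sigma},\qquad|R''|_{r-\sigma}\lesssim\eta^2M^{-\beta}. \tag{16}$$
For a matrix function $R$, let $R_\circ=\frac12(R-JRJ)$ be the part that commutes with $J$. Define
$$\mathcal PR=\Gamma\operatorname{av}(\Gamma^{-1}R_\circ\Gamma)\,\Gamma^{-1},\qquad\mathcal LR=DR-[JS',R].$$
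Both maps preserve Hamiltonian matrix functions.

For fixed $\omega$, choose an orthonormal basis $v_j^\pm$ with $Jv_j^\pm=\pm\mathrm iv_j^\pm$ and $S'v_j^\pm=\mu_jv_j^\pm$. The functions
$$e^{\mathrm i\ell\cdot\varphi}\,v_j^\varsigma(v_{j'}^{\varsigma'})^*,\qquad\varsigma,\varsigma'\in\{+,-\},$$
are eigenfunctions of $\mathcal L$, with eigenvalues $\mathrm i(\omega\cdot\ell-\varsigma\mu_j+\varsigma'\mu_{j'})$. The map $\mathcal P$ fixes those with $\varsigma=\varsigma'$ and $\ell=\varsigma(\ell^j-\ell^{j'})$, and it annihilates the others.

In particular $\mathcal P$ is a Fourier multiplier. Apply the bound $|\mathcal PR|_0\le|\Gamma|_0^4|R|_0$ to single harmonics. It shows that $\mathcal P$ has norm $\lesssim1$ for every $|\cdot|_{r'}$.

Consider $\mathcal A=\mathcal L(1-\mathcal P)+\mathcal P$ on each harmonic $|\ell|\le K$. It is normal for the Hilbert–Schmidt product. By (A2), its eigenvalues have modulus at least $\gamma M^{-\tau}$. By (A1), $\operatorname{Lip}\mathcal A\lesssim1$. The Hilbert–Schmidt and operator norms differ by a factor at most $2M$. So (13) shows that $\mathcal A^{-1}\Pi_K$ has norm $\lesssim\gamma^{-1}$.

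Moreover, $\mathcal A$ is injective, hence bijective, on the finite-dimensional real space of Hamiltonian trigonometric polynomials with harmonics $|\ell|\le K$. We may therefore define a Hamiltonian $\Psi=\Psi_n$ and a normal form $Z_n$ by
$$\Psi=\mathcal A^{-1}(1-\mathcal P)\Pi_KR'',\qquad\Gamma JZ_n\Gamma^{-1}=\mathcal P\Pi_KR''.$$
They satisfy $\mathcal L\Psi=(1-\mathcal P)\Pi_KR''$ and
$$\gamma|\Psi_n|_{r-\sigma}+|Z_n|_0\lesssim|R''|_{r-\sigma}. \tag{17}$$
Together with (15) and (16), this gives (12).

Now use the identity
$$(e^\Psi)^\#(JS'+R'')=JS'+e^{-\Psi}R''e^\Psi-\int_0^1e^{-t\Psi}(\mathcal L\Psi)e^{t\Psi}\,dt.$$
Its right side equals $JS'+\Gamma JZ_n\Gamma^{-1}+\tilde R$, where
$$|\tilde R-(1-\Pi_K)R''|_{r-\sigma}\lesssim|\Psi|_{r-\sigma}|R''|_{r-\sigma}.$$
Since $\Gamma^{-1}D\Gamma=J\sum_\ell(\omega\cdot\ell)P_\ell$, applying $\Gamma^\#$ gives $JS_{n+1}+R_{n+1}$, with $R_{n+1}=\Gamma^{-1}\tilde R\Gamma$. By (6),
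$$|R_{n+1}|_{r_{n+1}}\lesssim M^{-\beta}|R''|_{r-\sigma}\lesssim\eta^2M^{-2\beta}. \tag{18}$$
For $\beta$ large it follows that $|R_{n+1}|_{r_{n+1}}\le\eta^2M^{-\chi\beta}\le\eta^2M_{n+1}^{-\beta}$. ∎

Each $\Gamma$ is orthogonal, and $\sum_n|\Psi_n|_0\le2\epsilon$. With (9), this shows that at every stage and for real $\varphi$,
$$\|\Phi_n(\varphi)^{\pm1}\|\le4,\qquad\|\Phi'(\varphi)^{\pm1}\|\le4. \tag{19}$$

### The limit

**Lemma 3.** Suppose that $\omega$ belongs to the parameter set at every stage. Then $y=\lim y_n$ gives a response solution with $\|u\|_s\le2\eta$. Its linearized propagator satisfies $\|U(t)\|_{\mathbf H^0\to\mathbf H^0}\le16$, and
$$U(t)x=\lim_{n\to\infty}\Phi_n(\omega t)e^{tJS_n}\Phi_n(0)^{-1}x\qquad\Big(x\in\bigcup_n\mathbf H_n\Big). \tag{20}$$

*Proof.* For the modes of $\mathbf H_{n+1}$ we have $W(\max(|\ell|,\lambda_j))^s\le M^{2s}e^{\sigma|\ell|}$. Hence, by (12),
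$$\|\Lambda^{-1/2}h_n^1\|_s\le M^{2s+2}|h_n|_{r-\sigma}\le2^{-n}\eta.$$
Also by (12), $y_n$ converges uniformly in $\mathbf H^1$. Since $E_n\to0$ and $F_n\to F$ uniformly, the limit solves $Dy=V(y)+F$.

Put $a=\lim a_n$. The function $a(\omega t)$ is $C^1$ and close to $1$. For the system
$$\dot x^1=\Lambda x^2,\qquad\dot x^2=-a\Lambda x^1,$$
the quantities $a|x_j^1|^2+|x_j^2|^2$ obey a Gronwall bound that is uniform in $j$. The remaining rank-one part of $X(y)$ is bounded on $\mathbf H^0$ and continuous in $t$. So the linearized equation is well posed in $\mathbf H^0$.

Let $x_n(t)$ be the expression under the limit in (20). By (19), $\|x_n(t)\|\le16\|x\|$. Moreover
$$\dot x_n-X(y)x_n=\big(X(y_n)-X(y)\big)x_n-\Phi_nR_ne^{tJS_n}\Phi_n(0)^{-1}x.$$
Since $x_n(t)\in\mathbf H_n$, the right side has norm at most
$$C\Big(\sum_{i\ge n}M_i^2|h_i|_0+|R_n|_0\Big)\|x\|,$$
which tends to $0$. Duhamel's formula gives (20). The bound on $U(t)$ follows by density. ∎

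## 4. Proof of Theorems 1 and 2

Take $N_n=K_n=2^nN_0$, $k=1$ and $\tau=9$. Then (5) holds. All labels are $0$.

Let $\mathcal G_0\subset I^\nu$ be the set where (4) holds. Given stage $n$ on $\mathcal G_n$, apply Lemma 1, and let $\mathcal G_{n+1}$ be the subset of $\mathcal G_n$ where (A2) holds. These sets are compact. Put $\mathcal G=\bigcap_n\mathcal G_n$.

### Verification of (A1)

We have
$$|\Phi_{n+1}|_{r_{n+1}}\le(|\Phi_n|_{r_n}+M_n^7)\exp|\Psi_n|_{r_{n+1}}.$$
By (12), it follows that $|\Phi_n|_{r_n}\le2nM_n^7$. Hence $|\Phi'|_{r-\sigma}\le M^9$.

Extend each $Z_i$ and $\Psi_i$ by zero. Then $S'=\operatorname{diag}(\hat\lambda_j)+\sum_{i<n}Z_i$ on $\mathbf H_{n+1}$. Put $\mathfrak a_n=\operatorname{av}\sqrt{a_n}$. For a mode added at step $i\le n$, (9) and (12) give
$$|\hat\lambda_j-\mathfrak a_n\lambda_j|_0\le C\eta^2+CM_i\,\eta\sum_{i\le l<n}|h_l|_0\le C\eta^2.$$
Therefore
$$S'=\mathfrak a_n(\Lambda+\tilde Z),\qquad|\mathfrak a_n-1|_0+|\tilde Z|_0\le C\eta^2. \tag{21}$$
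This proves (A1), so Lemma 2 applies on $\mathcal G_{n+1}$. It also gives $\mu_j\ge\lambda_1/2$, so the conditions in (A2) with $\ell=0$ hold automatically.

### The measure estimate

Fix $\ell\ne0$. Let $v=(\operatorname{sign}\ell_i)_i$ and $\|\ell\|_1=\sum_i|\ell_i|$. Suppose that a Borel set $\mathcal B\subset I^\nu$ meets each line $\omega+tv$ in a set of $t$-measure at most $t_0$. Then
$$\mathbb P(\mathcal B)\le t_0\|\ell\|_1/|I|. \tag{22}$$
To see this, freeze the coordinates outside the support of $\ell$. Parametrize the remaining cube by $x+tv$, with $x$ on one of the at most $\|\ell\|_1$ faces through which $v$ enters. The Jacobian is $1$, and Fubini's theorem gives (22).

In particular, $\mathbb P(I^\nu\setminus\mathcal G_0)\le C\gamma\sum_\ell W(|\ell|)^{-2}\le C\gamma$.

By (21) and the min–max principle, the functions $1/\mathfrak a_n$ and $\mu_j/\mathfrak a_n$ have Lipschitz constants at most $C\epsilon$, uniformly in $j$ and $n$. Let $\phi$ be one of the expressions in (A2), with $\ell\neq0$, divided by $\mathfrak a_n$. Since $|\omega\cdot\ell|\le\|\ell\|_1$,
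$$\phi(\omega+tv)-\phi(\omega)\ge(1-C\epsilon)\,t\|\ell\|_1\ge t\|\ell\|_1/2$$
whenever $t>0$ and both points lie in $\mathcal G_n$.

By (22), each condition in (A2) removes measure at most $C\gamma M^{-9}$. There are at most $3M^5$ conditions. Summing over $n$ gives $\mathbb P(I^\nu\setminus\mathcal G)\le C\gamma$. Lemma 3 now proves (a).

### Reducibility and stability

Fix $\omega\in\mathcal G$. By (12), the norms of $\Psi_n(\varphi)$ and $Z_n$, as maps $\mathbf H^0\to\mathbf H^s$, are at most $M_n^{s-\beta/2}$. These bounds are summable. So we can define
$$\Phi=\Big(\bigoplus_jT_j\Big)e^{\Psi_0}e^{\Psi_1}\cdots,\qquad S=\operatorname{diag}(\hat\lambda_j)+\sum_nZ_n.$$
For $0\le s'\le s$, the operators $\Phi(\varphi)^{\pm1}$ are uniformly bounded and strongly continuous on $\mathbf H^{s'}$. They are symplectic. The operator $S$ is self-adjoint with domain $\mathbf H^1$, commutes with $J$, and satisfies $S\ge\lambda_1/4$.

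The partial products and sums, restricted to $\mathbf H_n$, are $\Phi_n$ and $S_n$. Hence (20) gives
$$U(t)=\Phi(\omega t)e^{tJS}\Phi(0)^{-1}.$$

We have $\hat\lambda_j/\lambda_j\in[\frac12,2]$, and $\sum Z_n$ maps $\mathbf H^0$ into $\mathbf H^s$. Therefore $S:\mathbf H^{l+1}\to\mathbf H^l$ is an isomorphism for each integer $0\le l\le s$. Thus $\|S^sx\|$ is an equivalent norm on $\mathbf H^s$, and $e^{tJS}$ preserves it. Interpolation with $\mathbf H^0$ proves (b). This completes the proof of Theorem 2.

### Smooth forcing

Let $\nu<\infty$, and let $f$ be as in (c). Here constants may depend on all the data, but not on $n$ or $j$.

Call a sequence *negligible* if it is $O(2^{-ln})$ for every $l$. Since $M_n=O(2^{pn})$, multiplication by a fixed power of $M_n$ preserves this property. If $0\le x_{n+1}\le2^{-n}(x_n+x_n')$ with $x_n'$ negligible, then $x_n$ is negligible.

As in (7), the sequence $|F_{n+1}-F_n|_{r_n}$ is negligible. By (15), so are $|E_n|_{r_n}$ and $|h_n|_{r_n-\sigma_n}$. Since $\sigma_n\ge1/K_n$, every $\varphi$-derivative of every $\Lambda^lh_n$ is negligible in $|\cdot|_{r_{n+1}}$. This proves that $u$ is smooth. It also shows that each $\varphi$-derivative of $a_n$ is bounded in $|\cdot|_{r_n}$, uniformly in $n$.

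Now differentiate (10) repeatedly in $\varphi$. On the right side, the highest derivative of the trigonometric polynomial $z$ is multiplied by
$$3-3(1+z)^{-4}-(a_n-1),$$
which has norm at most $\frac12$. By induction on the order, all derivatives of $z$ and of $G(z)$ are bounded in $|\cdot|_{r_n}$, uniformly in $n$ and $j$.

Since $\psi_j=-(1-\Pi_{N_n})G(z)$, the sequence $\max_j|\psi_j|_{r_n}$ is negligible. By (11), (16) and (18), so is $|R_n|_{r_n}$. By (17), so are $|\Psi_n|_0$ and $|Z_n|_0$. The proof of (b) therefore applies for every $s$. This proves (c). ∎

## 5. Proof of Theorem 3

After rescaling we may assume that $\max_i|\bar\omega_i|=1$ and $\Xi=[\xi_0,1]$ with $\xi_0>0$. Take $\gamma=1$, $\tau=700$, $k=10p$, and
$$K_0=A,\qquad K_{n+1}=K_n^{\sqrt2},\qquad N_n=K_n^{1/k}\quad(n\ge1).$$
For $A$ large, (5) holds with $\chi=\sqrt2$, and
$$K_n\le M_n\le K_n^{3p},\qquad M_{n+1}\ge M_n^{9/8},\qquad L\le K_n^{1/5},\qquad r_{n+1}LK_n\le1. \tag{23}$$
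The bound on $L=\frac12\dim\mathbf H_{n+1}$ uses (W). For $A$ large we also have
$$|\xi\bar\omega\cdot\ell|\ge W(|\ell|)^{-1}\qquad(\xi\in\Xi,\ \ell\ne0), \tag{24}$$
which implies (4).

At stage $n$ the parameter set is a disjoint union of at most $M_n^{600}$ intervals. All norms are taken on each interval separately. In addition to (8), we assume inductively that
$$|S_n|_0\le M_n^{64},\qquad|\Phi_n|_{r_n}\le M_n^{600}.$$
Lemma 1 then gives $|S'|_0\le M^{65}$ and $|\Phi'|_{r-\sigma}\le M^{601}$.

### Choice of labels

Subdivide the parameter set into at most $M^{601}$ intervals of length at most $M^{-69}$. On each of them, every function $\omega\cdot\ell-\mu_j+\mu_{j'}$ with $|\ell|\le K$ varies by at most $M^{-3}$.

Fix one such interval and a point $\xi_*$ in it. Call $(j,j',\ell)$ an *edge* between $j$ and $j'$ if $|\ell|\le K$ and
$$|\omega\cdot\ell-\mu_j+\mu_{j'}|\le2M^{-3}\qquad\text{at }\xi_*.$$
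Choose a rooted spanning forest of this graph. Give each root the label $0$, and define the other labels by requiring $\ell=\ell^j-\ell^{j'}$ on the edges of the forest. Then $|\ell^j|\le(L-1)K$.

For an arbitrary edge, put $\ell'=\ell-\ell^j+\ell^{j'}$. Summing along the paths from $j$ and $j'$ to their common root gives
$$|\ell'|\le2LK\le K^2,\qquad|\xi_*\bar\omega\cdot\ell'|\le4LM^{-3}<M^{-2}\le W(K^2)^{-1}.$$
By (24), $\ell'=0$. Hence, on the whole interval,
$$|\omega\cdot\ell-\mu_j+\mu_{j'}|\ge M^{-3}\qquad\text{if }|\ell|\le K\text{ and }\ell\ne\ell^j-\ell^{j'}.$$
This is the third condition in (A2), and no parameter has been excluded to obtain it.

Taking $\ell=0$ shows that eigenvalues with different labels stay $M^{-3}$ apart. The contour integral formula for spectral projections then gives $\operatorname{Lip}P_\ell\le CLM^3\operatorname{Lip}S'$. So $|P_\ell|_0\le M^{69}$. By (23), $|\Gamma|_{r_{n+1}}\le M^{70}$. Thus (A1) holds.

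### Monotonicity

We claim that, almost everywhere on each interval,
$$\partial_\xi(\mu_j/\xi)\le-\lambda_1/64. \tag{25}$$

Let $\mathcal H$ be given by (3) at $y_n$. Then $|\Lambda^{-1/2}\mathcal H\Lambda^{-1/2}-1|_0\le C\eta^2$. Hence $\partial_\xi(\mathcal H/\xi)\le-\Lambda/2$ as quadratic forms. Put
$$Y=\xi^{-1}(JS'+R')=\Phi'^{-1}\big(\xi^{-1}J\mathcal H\Phi'-\bar\omega\cdot\partial_\varphi\Phi'\big),\qquad\Theta=\Phi'^{-1}\partial_\xi\Phi'.$$
All Fourier coefficients are Lipschitz in $\xi$ with summable bounds, so we may differentiate for almost every $\xi$. We obtain
$$\partial_\xi Y=J\Phi'^T\partial_\xi(\mathcal H/\xi)\Phi'+[Y,\Theta]-\bar\omega\cdot\partial_\varphi\Theta. \tag{26}$$

At a point where $S'$ and $\mu_j$ are differentiable, there is a unit vector $v$ with
$$Jv=\mathrm iv,\qquad S'v=\mu_jv,\qquad\partial_\xi\mu_j=v^*(\partial_\xi S')v.$$
Indeed, let $v$ be a limit of unit eigenvectors $v_t$ at $\xi+t$, along a sequence $t\to0$, and use
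$$v^*\big(S'(\xi+t)-S'(\xi)\big)v_t=\big(\mu_j(\xi+t)-\mu_j(\xi)\big)v^*v_t.$$

Average (26) over $\varphi$ and take the matrix element $v^*(\cdot)v$. The last term disappears. So does the commutator with $JS'$, because $v$ is an eigenvector of this skew-Hermitian matrix. By (19), $\|\Phi'v\|\ge\frac14$. Therefore
$$\partial_\xi(\mu_j/\xi)\le-\lambda_1/32+C|R'|_0|\Phi'|_0^2.$$
The last term is $\lesssim M^{-\beta}$, which proves (25).

### Conclusion

For $|\ell|\le K$, remove the $\xi$ for which
$$|\bar\omega\cdot\ell-\mu_j/\xi|<M^{-\tau}/\xi_0\qquad\text{or}\qquad|\bar\omega\cdot\ell-(\mu_j+\mu_{j'})/\xi|<M^{-\tau}/\xi_0.$$
There are at most $2ML^2\le M^2$ conditions. By (25), each removes from each interval at most one subinterval, of length at most $CM^{-\tau}$.

The total measure removed is at most $CM^{603-\tau}\le M^{-1}$. At most $M^{604}\le M_{n+1}^{600}$ intervals remain, and (A2) holds on them. Lemma 2 and (23) give
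$$|S_{n+1}|_0\le M^{72}\le M_{n+1}^{64},\qquad|\Phi_{n+1}|_{r_{n+1}}\le M^{672}\le M_{n+1}^{600}.$$
This closes the induction.

Altogether we remove measure at most $\sum_nM_n^{-1}\le2/A$. This is as small as we wish, and $q$ does not depend on $A$. Once $A$ is fixed, the iteration applies for all sufficiently small $\delta$. Lemma 3 gives the solution and its stability in $\mathcal E^0$. ∎

## 6. Optimality

*Proof of Theorem 4.* Choose integers $n_k\ge2$ with $n_{k+1}>n_k^3$ and $\mathcal N(n_k)\ge n_k^{4k+7}$. Let the eigenvalues of $\Lambda^2$ come in blocks. Block $k$ is the arithmetic progression from $n_k^2$ to $n_k^6$ with step $n_k^{-4k}$. It has at most $n_k^{4k+6}$ elements. So, for $n_k\le x<n_{k+1}$,
$$\#\{j:\lambda_j\le x\}\le kn_k^{4k+6}\le\mathcal N(x).$$
For $j$ in block $k$, put $f_j(\varphi)=n_k^{-3k}\cos(n_k^2\varphi_1)$. Then $f\in C^l(\mathbb T^\nu;H^l)$ for every $l$, because $\sum_kn_k^{6+10l-2k}<\infty$.

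Suppose that $u$ is a response solution. Then $a=1+\|\Lambda u\|^2$ is continuous, with $1\le a\le a_+$ for some $a_+$. Let $d\varphi$ be normalized Haar measure. The operator $\mathcal T=-a^{-1}D^2$ is self-adjoint and nonnegative on $L^2(a\,d\varphi)$.

Fix $k$, and write $n=n_k$, $g=\cos(n^2\varphi_1)$ and $\Omega=n^2\omega_1$. Then $\mathcal Tg=\Omega^2g/a$. For $j$ in block $k$,
$$(\lambda_j^2-\mathcal T)u_j=\delta n^{-3k}g/a. \tag{27}$$
The spectral measure $\mu$ of $g$ satisfies
$$\int d\mu\le a_+/2,\qquad\int E\,d\mu=\Omega^2/2,\qquad\int E^2d\mu\le\Omega^4/2.$$
So the ranges $E<n^2$ and $E>n^6$ contribute only $O(n^2)$ to the middle integral, which equals $n^4\omega_1^2/2$. For large $k$, therefore, $\int_{[n^2,n^6]}E\,d\mu\ge\Omega^2/4$.

The spectral measure of $g/a$ is $\Omega^{-4}E^2d\mu$. By the Cauchy–Schwarz inequality, it gives mass at least $1/(8a_+)$ to $[n^2,n^6]$.

Every point of this interval lies within $n^{-4k}$ of some $\lambda_j^2$ in block $k$. Hence (27) and the spectral theorem give
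$$\sum_{j\text{ in block }k}\|u_j\|_{L^2(a\,d\varphi)}^2\ge\frac{\delta^2n^{-6k}n^{8k}}{8a_+}.$$
The right side tends to infinity with $k$. This contradicts $u\in L^2(\mathbb T^\nu;H)$. ∎

**The measure bound.** The relation between amplitude and excluded measure in Theorem 1 is also sharp. Suppose that $\hat f_j(\ell)\ne0$ for some $\ell\neq0$, and that the hyperplane $\omega\cdot\ell=\lambda_j$ meets the interior of $I^\nu$. If a response solution satisfies $\sup\|\Lambda u\|\le C_1\delta/\gamma$, then the $(\ell,j)$ Fourier coefficient of the equation gives
$$|\hat f_j(\ell)|\le C\big(\gamma^{-1}|\lambda_j^2-(\omega\cdot\ell)^2|+\delta^2\gamma^{-3}\big),$$
with $C$ depending on $C_1$. When $\delta^2\gamma^{-3}$ is small, this inequality fails on a slab whose measure is at least a constant times $\gamma$.

## References

[1] P. Baldi, *Periodic solutions of forced Kirchhoff equations*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 8 (2009), 117–141.

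[2] P. Baldi, M. Berti, E. Haus, R. Montalto, *Time quasi-periodic gravity water waves in finite depth*, Invent. Math. 214 (2018).

[3] M. Berti, P. Bolle, *Sobolev quasi-periodic solutions of multidimensional wave equations with a multiplicative potential*, Nonlinearity 25 (2012).

[4] Y. Chen, J. Geng, *Linearly stable KAM tori for higher dimensional Kirchhoff equations*, J. Differential Equations (2022).

[5] Y. Chen, J. Geng, G. Zhou, *Linearly stable KAM tori for one dimensional forced Kirchhoff equations under periodic boundary conditions*, arXiv:2509.04861.

[6] L. Corsi, R. Montalto, *Quasi-periodic solutions for the forced Kirchhoff equation on $\mathbb T^d$*, Nonlinearity 31 (2018), 5075–5109.

[7] L. Corsi, R. Montalto, M. Procesi, *Almost-periodic response solutions for a forced quasi-linear Airy equation*, arXiv:2006.00313.

[8] L. H. Eliasson, *Almost reducibility of linear quasi-periodic systems*, Proc. Sympos. Pure Math. 69 (2001).

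[9] R. Montalto, *Quasi-periodic solutions of forced Kirchhoff equation*, NoDEA Nonlinear Differential Equations Appl. 24 (2017), article 9; arXiv:1602.05093.

[10] R. Montalto, *A reducibility result for a class of linear wave equations on $\mathbb T^d$*, arXiv:1702.06880.

[11] J. Moser, *A rapidly convergent iteration method and non-linear partial differential equations I, II*, Ann. Scuola Norm. Sup. Pisa 20 (1966).

[12] J. Moser, J. Pöschel, *An extension of a result by Dinaburg and Sinai on quasi-periodic potentials*, Comment. Math. Helv. 59 (1984).
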